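\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\TopS}{\Sigma_{\mathrm{top}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}

\title{Compactness properties of co-nilpotent subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

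\begin{document}
\maketitle

\begin{abstract}
Bux, Hartmann and Quintanilha proved that a closed normal subgroup $N$ of a locally compact group $G$, with $G/N$ abelian, is of type $\mathrm C_n$ if all characters vanishing on $N$ lie in $\TopS^n(G)$. We show that ``abelian'' can be replaced by ``nilpotent'', with the same hypothesis on characters. This appears to be new even for discrete groups and $n=1$. It implies that if a group and its commutator subgroup are finitely generated, then so is every term of the lower central series. In particular, all terms of the Johnson filtrations are finitely generated in every genus and every rank at least~$4$.

More generally, for nilpotent $G/N$ we determine from $\TopS^n(G)$ which $G$-invariant characters lie in $\TopS^n(N)$. The main tool is an extension theorem: if $N$ is of type $\mathrm C_n$ and $G/N$ is amenable, then every $G$-invariant character outside $\TopS^n(N)$ extends to $G$. Finally, we prove that among finitely generated virtually solvable quotients, the criterion is valid exactly for the finite-by-nilpotent ones.
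\end{abstract}

\tableofcontents

\section{Introduction}

Finite generation, finite presentability and the higher finiteness properties $\mathrm F_n$ do not in general pass to normal subgroups. When the quotient is abelian, the $\Sigma$-sets of Bieri, Neumann, Strebel and Renz \cite{BNS87,BR88,Ren88} say exactly when they do. These are sets $\Sigma^n(G)$ of characters $G\to\RR$, and a co-abelian subgroup $N$ of a group $G$ of type $\mathrm F_n$ is itself of type $\mathrm F_n$ precisely when $\Sigma^n(G)$ contains the space $N^\perp$ of characters that vanish on $N$.

For locally compact groups, the role of $\mathrm F_n$ is played by the compactness property $\mathrm C_n$ of Abels and Tiemeyer \cite{AT97}. Extending definitions of Kochloukova for $n\le2$, Bux, Hartmann and Quintanilha constructed sets $\TopS^n(G)$ of continuous characters, which agree with $\Sigma^n(G)$ for discrete $G$. Their work culminates in the theorem that, for $G/N$ abelian,
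\[N^\perp\subseteq\TopS^n(G)\quad\implies\quad N\text{ is of type }\mathrm C_n\]
\cite[Theorem~11.1]{BHQa}. A homological version appears in \cite[Theorem~K]{BHQb}.

Characters see only the abelianization of $G/N$, so one expects that nilpotent quotients call for more information. Earlier work, all of it on discrete groups, does use more. Klinge \cite{Kli23} characterized finite generation of co-nilpotent subgroups by enlarging $\Sigma^1(G)$ to a set of partial orders on $G$. Church, Ershov and Putman \cite{CEP22}, for Torelli groups, and Kuckuck \cite{Kuc26}, for fibre products, move along a central series and at each step study the $\Sigma$-sets of an intermediate subgroup, using the particular structure of their groups. For the related question of cohomological dimension, Fisher and Klinge \cite{FK24} replace characters by multicharacters.

The purpose of this article is to show that, for the properties $\mathrm F_n$ and $\mathrm C_n$, the characters of $G$ already suffice.

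\subsection{Main results}

Throughout, groups are locally compact and Hausdorff, characters are continuous, and $n\ge1$ is an integer. As in \cite{BHQa}, the zero character is allowed, and it lies in $\TopS^n(G)$ if and only if $G$ is of type $\mathrm C_n$. We consider a closed normal subgroup $N$ and the associated sequence
\[1\to N\to G\xrightarrow{p}Q\to1.\]
A group is \textbf{compact-by-nilpotent} if it has a compact normal subgroup with nilpotent quotient.

\begin{mainthm}[Co-nilpotent subgroups]\label{thm:A}
Suppose $Q$ is nilpotent, or more generally compact-by-nilpotent. If $N^\perp\subseteq\TopS^n(G)$, then $N$ is of type $\mathrm C_n$. The converse holds if $Q$ is compactly generated.
\end{mainthm}

Write $\gamma_1G=G$ and $\gamma_{k+1}G=[G,\gamma_kG]$. For $k\ge2$ all characters vanish on $\gamma_kG$, so the hypothesis of Theorem~\ref{thm:A} for $N=\overline{\gamma_kG}$ does not depend on $k$.

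\begin{maincor}[The lower central series]\label{cor:B}
For $G$ compactly generated, the following are equivalent:
\begin{enumerate}
\item every character of $G$ lies in $\TopS^n(G)$,
\item $\overline{\gamma_kG}$ is of type $\mathrm C_n$ for some $k\ge2$,
\item $\overline{\gamma_kG}$ is of type $\mathrm C_n$ for every $k\ge1$.
\end{enumerate}
In particular, if the commutator subgroup of a finitely generated discrete group is of type $\mathrm F_n$, then so is every term of the lower central series.
\end{maincor}

Let $\mathcal I_g^b$ be the Torelli group of an oriented surface of genus $g$ with $b\in\{0,1\}$ boundary components. Let $\mathrm{IA}_r$ be the group of automorphisms of the free group of rank $r$ that act trivially on its abelianization. Ershov and He \cite{EH18} proved that their commutator subgroups are finitely generated for $g\ge12$ and $r\ge4$, and Church, Ershov and Putman \cite{CEP22} improved the first bound to $g\ge4$. For $k\ge3$, the latter authors obtained finite generation of $\gamma_k\mathcal I_g^b$ for $g\ge2k-1$, of $\gamma_k\mathrm{IA}_r$ for $r\ge4k-3$, and of the $k$-th term of the Johnson filtration of $\mathrm{IA}_r$ for $r\ge2k+3$. We remove the dependence on $k$.

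\begin{maincor}[The Johnson filtrations]\label{cor:C}
Let $G=\mathcal I_g^b$ with $g\ge4$ and $b\in\{0,1\}$, or $G=\mathrm{IA}_r$ with $r\ge4$. Then every subgroup of $G$ that contains a term of the lower central series is finitely generated. This includes all terms of the Johnson filtration.
\end{maincor}

Theorem~\ref{thm:A} is the case $\chi=0$ of a statement about $\TopS^n(N)$. It is observed in \cite[Remark~11.2]{BHQa} that the restriction to $N$ of a character in $\TopS^n(G)$ may fail to lie in $\TopS^n(N)$, even if $Q=\ZZ$ and $N^\perp\subseteq\TopS^n(G)$. The remedy is to consider all extensions at once. Call a character of $N$ \textbf{$G$-invariant} if it is invariant under conjugation by $G$, and for such a character $\chi$ put
\[\mathcal E(\chi):=\{\psi\colon G\to\RR\text{ a character}\mid\psi|_N=\lambda\chi\text{ for some }\lambda\ge0\}.\]
Thus $\mathcal E(\chi)\supseteq\mathcal E(0)=N^\perp$.

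\begin{mainthm}[Invariant characters]\label{thm:D}
Suppose $Q$ is compact-by-nilpotent, and let $\chi$ be a $G$-invariant character of $N$. If $\mathcal E(\chi)\subseteq\TopS^n(G)$, then $\chi\in\TopS^n(N)$. The converse holds if $Q$ is compactly generated.
\end{mainthm}

For discrete groups, with $Q$ abelian and $\chi$ the restriction of a character of $G$, this follows from Renz's theorem and a theorem of Kochloukova and Mendon\c{c}a \cite[Theorem~1.1]{KM20}. The new phenomenon concerns characters that do not extend to $G$. It is not limited to nilpotent quotients (Theorem~\ref{thm:extension} in the text):

\begin{mainthm}[Extending characters]\label{thm:E}
Suppose $N$ is of type $\mathrm C_n$ and $Q$ is amenable. Then every $G$-invariant character of $N$ that does not lie in $\TopS^n(N)$ extends to a character of $G$.
\end{mainthm}

Thompson's groups show that amenability cannot be dropped here (Remark~\ref{rem:thompson}). The hypothesis on $Q$ in Theorem~\ref{thm:A} is also sharp, in the following sense (Theorem~\ref{thm:sharp}).

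\begin{mainthm}[Sharpness]\label{thm:F}
For a finitely generated virtually solvable discrete group $Q$, the following are equivalent:
\begin{enumerate}
\item $Q$ is finite-by-nilpotent,
\item for every sequence $1\to N\to G\to Q\to1$ with $G$ discrete and finitely generated, $N$ is finitely generated if and only if $N^\perp\subseteq\Sigma^1(G)$.
\end{enumerate}
\end{mainthm}

\subsection{Structure of the article}

Section~\ref{sec:prelim} lists the results we take from \cite{BHQa} and translates them into the language of Rips complexes.

Section~\ref{sec:raising} develops a criterion for membership in $\TopS^n$ in terms of maps that raise character values, and uses it to pass from $N$ up to $G$.

Section~\ref{sec:extension} contains the main idea. Given $\chi\notin\TopS^n(N)$, we measure how far $\chi$-values can be raised by maps that stay close to conjugation by an element $g\in G$. The result is a superadditive function of $g$, and averaging it proves Theorem~\ref{thm:E}.

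Section~\ref{sec:abelian} treats the passage from $G$ down to $N$ for abelian quotients and nonzero characters.

In Section~\ref{sec:nilpotent} we deduce Theorems \ref{thm:A} and~\ref{thm:D} and the two corollaries. A reader interested only in discrete groups and nilpotent quotients will find in Remark~\ref{rem:discrete} a second, short proof of the first assertion of Theorem~\ref{thm:A}, which uses only the classical theory.

Finally, Section~\ref{sec:sharp} proves Theorem~\ref{thm:F}.

\section{Preliminaries -- Rips complexes}\label{sec:prelim}

\subsection{A recap of \texorpdfstring{$\TopS^n$}{the Sigma-sets}}

For a set $Y$, let $\E Y$ be the simplicial set whose $k$-simplices are the $(k+1)$-tuples in $Y$. It is contractible if $Y\ne\emptyset$. Given a character $\chi$ of $G$ and a compact $C\subseteq G$, put
\[G_\chi:=\chi^{-1}(\RR_{\ge0}),\qquad(G\cdot\E C)_\chi:=\E G_\chi\cap\bigcup_{g\in G}g\cdot\E C.\]
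By \cite[Proposition~3.8]{BHQa}, we have $\chi\in\TopS^n(G)$ if and only if each compact $C$ lies in a compact $D$ for which the inclusion
\begin{equation}\label{eq:def}
(G\cdot\E C)_\chi\hookrightarrow(G\cdot\E D)_\chi
\end{equation}
is trivial on $\pi_k$ for all $k\le n-1$ and all basepoints. Spaces of characters carry the compact-open topology. We will use the following results.

\begin{thm}[Bux--Hartmann--Quintanilha]\label{thm:BHQ}\leavevmode
\begin{enumerate}
\item $G$ is of type $\mathrm C_n$ if and only if $0\in\TopS^n(G)$, if and only if $\TopS^n(G)\ne\emptyset$. In this case $G$ is compactly generated.
\item If $H\le G$ is closed and cocompact, then a character $\chi$ lies in $\TopS^n(G)$ if and only if $\chi|_H\in\TopS^n(H)$.
\item If $G$ is compact, or compactly generated and abelian, then all its characters lie in $\TopS^n(G)$.
\item If $N$ is of type $\mathrm C_n$ and $\chi\in\TopS^n(Q)$, then $\chi\circ p\in\TopS^n(G)$.
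\item If $\chi$ ranges over a compact subset of $\TopS^n(G)\setminus\{0\}$, then for each $C$ the set $D$ in \eqref{eq:def} can be chosen independently of $\chi$.
\item If $Q$ is abelian and $N^\perp\subseteq\TopS^n(G)$, then $N$ is of type $\mathrm C_n$.
\end{enumerate}
\end{thm}

In \cite{BHQa} these are, in order, Proposition~3.5 together with Section~5, Theorem~7.3, Proposition~3.3 and Corollary~7.4, Theorem~8.2, Corollary~10.8, and Theorem~11.1.

\subsection{Coarse connectedness}

We shall not need equivariant maps, so it is convenient to work with simplicial complexes and continuous maps between them. This is close to the coarse-geometric viewpoint of \cite{BHQb}.

A \textbf{scale} is a compact symmetric neighborhood of $1$ in $G$. Every compact set lies in a scale. For a scale $C$ and a subset $Y\subseteq G$, the \textbf{Rips complex} $\R_C(Y)$ has as simplices the finite nonempty sets $\sigma\subseteq Y$ with $\sigma^{-1}\sigma\subseteq C$. We identify it with its realization in the weak topology. A point $x$ is thus a convex combination of elements of $Y$, and $\supp(x)$ denotes the set of those with nonzero coefficient. Left translation by $g$ is an isomorphism $\R_C(Y)\to\R_C(gY)$.

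For complexes $X\subseteq X'$, we write
\[X\prec X'\]
if every map $\mathbb S^k\to X$ with $0\le k\le n-1$ is null-homotopic in $X'$. This relation persists if $X$ is shrunk or $X'$ is enlarged. By cellular approximation, a sphere in the $n$-skeleton $X^{(n)}$ can then be filled in the $n$-skeleton of $X'$, and we always choose fillings in this way.

\begin{dfn}
A subset $Y\subseteq G$ is \textbf{coarsely $(n-1)$-connected} if for each scale $C$ there is a scale $D\supseteq C$ with $\R_C(Y)\prec\R_D(Y)$. A family of subsets is \textbf{uniformly} so if, for each $C$, one scale $D$ works for all its members.
\end{dfn}

If $Y$ lies in a closed subgroup $H$, it makes no difference whether scales are taken in $H$ or in $G$.

\begin{lem}[$\TopS^n$ via Rips complexes]\label{lem:rips}
A character $\chi$ lies in $\TopS^n(G)$ if and only if $G_\chi$ is coarsely $(n-1)$-connected. If $\Theta\subseteq\TopS^n(G)\setminus\{0\}$ is compact, then the family $\{tG_\theta\mid t\in G,\ \theta\in\Theta\}$ is uniformly coarsely $(n-1)$-connected.
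\end{lem}

\begin{proof}
For a scale $C$, let $S_C\subseteq\E G_\chi$ consist of the tuples whose underlying set is a simplex of $\R_C(G_\chi)$. Then $S_C\subseteq(G\cdot\E C)_\chi\subseteq S_{C^2}$. The maps $|S_C|\to\R_C(G_\chi)$ that fix the vertices and are affine on simplices commute with enlarging $C$. They are homotopy equivalences, because the preimage of each closed simplex $\sigma$ is the contractible subcomplex $|\E\sigma|$. This proves the first assertion. The second follows in the same way from Theorem~\ref{thm:BHQ}~(5) and left translation.
\end{proof}

\subsection{Bounded maps and local fillings}

\begin{dfn}
Let $B$ be a scale. A continuous map $f$ between subcomplexes of Rips complexes of $G$ is \textbf{$B$-bounded} if $\supp f(x)\subseteq\supp(x)B$ for all $x$. It is \textbf{bounded} if this holds for some $B$.
\end{dfn}

Compositions of bounded maps are bounded.

\begin{lem}[Straight-line homotopy]\label{lem:line}
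Let $X\subseteq\R_C(Y)$ be a subcomplex and let $f\colon X\to\R_D(Y)$ be $B$-bounded. Then $f$ takes values in $\R_{BCB}(Y)$, and is homotopic there to the inclusion of $X$.
\end{lem}

\begin{proof}
The point $(1-t)x+tf(x)$ is supported in $Y\cap\supp(x)B$, so it lies in $\R_{BCB}(Y)$. This homotopy is continuous because $f$ maps each closed simplex into a finite subcomplex.
\end{proof}

\begin{lem}[Bounded neighborhoods]\label{lem:nbhd}
Let $B,C,D$ be scales and let $Y\subseteq Y'\subseteq YB$.
\begin{enumerate}
\item Every sphere in $\R_C(Y')$ is homotopic in $\R_{BCB}(Y')$ to a sphere in $\R_{BCB}(Y)$. In particular, if $\R_{BCB}(Y)\prec\R_D(Y)$ with $D\supseteq BCB$, then $\R_C(Y')\prec\R_D(Y')$.
\item If $\R_C(Y)\prec\R_D(Y')$, then $\R_C(Y)\prec\R_{BDB}(Y)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $q\colon Y'\to Y$ with $q|_Y=\mathrm{id}$ and $q(y)\in yB$ for all $y$. For every scale $L$, it induces a $B$-bounded simplicial map $\R_L(Y')\to\R_{BLB}(Y)$. For (1), take $L=C$ and use Lemma~\ref{lem:line}. For (2), take $L=D$ and apply $q$ to fillings.
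\end{proof}

The next lemma replaces the finiteness arguments of the discrete theory.

\begin{lem}[Local fillings]\label{lem:local}
Let $\mathcal Y$ be a uniformly coarsely $(n-1)$-connected family. For each scale $C$ there is a scale $D\supseteq C$ such that, for every $Y\in\mathcal Y$ and every $A\subseteq Y$ with compact closure in $G$, some finite $F\subseteq Y$ satisfies
\[\R_C(A)\prec\R_D(A\cup F).\]
\end{lem}

\begin{proof}
Choose scales $C^3=D_0\subseteq\dots\subseteq D_n=:D$ with $\R_{D_j}(Y)\prec\R_{D_{j+1}}(Y)$ for all $Y\in\mathcal Y$. Let $A\subseteq Y$ be as stated, and nonempty. The interiors of the sets $aC$, for $a\in A$, cover $\overline A$, so there is a finite $F_0\subseteq A$ with $A\subseteq F_0C$. By Lemma~\ref{lem:nbhd}~(1) and cellular approximation, every sphere of dimension at most $n-1$ in $\R_C(A)$ is homotopic in $\R_{D_0}(A)$ to a sphere in the finite complex $Z:=\R_{D_0}(F_0)^{(n-1)}$.

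Extend the inclusion of $Z$ over the cone on $Z$ as follows. Send the cone point to a vertex in $F_0$, and inductively map the cone on each $j$-simplex into $\R_{D_{j+1}}(Y)$. This is possible because its boundary is a $j$-sphere already mapped into $\R_{D_j}(Y)$. The image of the cone is compact, so it lies in $\R_D(F)$ for a finite $F\subseteq Y$. This $F$ is as required.
\end{proof}

Applying the lemma $n$ times, starting from any scale, gives scales $C_0\subseteq\dots\subseteq C_n$ such that each pair $(C_k,C_{k+1})$ satisfies its conclusion. We call these \textbf{filling scales} for $\mathcal Y$.

\section{Raising character values}\label{sec:raising}

\subsection{Absorbing scales and the raising principle}

The results of this subsection are non-equivariant versions of \cite[Proposition~10.3, Lemma~9.3 and Proposition~10.6]{BHQa}, whose ideas go back to Bieri and Renz \cite{BR88,Ren88}.

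Call a scale $K$ \textbf{absorbing} if for every scale $C$ there is a bounded map $\R_C(G)^{(n)}\to\R_K(G)^{(n)}$.

\begin{lem}[Absorbing scales exist]\label{lem:absorb}
If $G$ is of type $\mathrm C_n$, then it has an absorbing scale.
\end{lem}

\begin{proof}
Let $C_0,\dots,C_n$ be filling scales for $\{G\}$ and put $K:=C_n$. Given $C$, we construct for $k=0,\dots,n$ a scale $B_k$ and a $B_k$-bounded map $f\colon\R_C(G)^{(k)}\to\R_{C_k}(G)^{(n)}$. On vertices, $f$ is the identity.

For the step from $k$ to $k+1$, put $A:=CB_k$ and choose a finite $F$ with $\R_{C_k}(A)\prec\R_{C_{k+1}}(A\cup F)$. If $\sigma$ is a $(k+1)$-simplex and $g$ is one of its vertices, then $\sigma\subseteq gC$, so $f(\partial\sigma)\subseteq\R_{C_k}(gA)$. Hence $f$ extends to a map of $\sigma$ into $\R_{C_{k+1}}(g(A\cup F))$. Take for $B_{k+1}$ any scale containing $A\cup F$.
\end{proof}

We extend every function $v\colon G\to\RR$ to points of Rips complexes by
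\[v(x):=\min\{v(g)\mid g\in\supp(x)\}.\]

\begin{lem}[The raising principle]\label{lem:raise}
Let $v\colon G\to\RR$ be a function, let $s\in\RR$ and $\varepsilon>0$, and put $Y:=\{g\in G\mid v(g)\ge s\}$. Let $C\subseteq K$ be scales with $\R_C(G)\prec\R_K(G)$. Suppose there is a $B$-bounded self-map $f$ of $\R_K(G)^{(n)}$ with
\[v(f(x))\ge\min\{s,\,v(x)+\varepsilon\}\quad\text{for all }x.\]
Then $\R_C(Y)\prec\R_{BKB}(Y)$.
\end{lem}

\begin{proof}
Let $\eta$ be a sphere of dimension at most $n-1$ in $\R_C(Y)$, which we may assume lies in the $n$-skeleton. Let $\mu$ be a filling of $\eta$ in $\R_K(G)^{(n)}$. The image of $\mu$ lies in a finite subcomplex, so $v$ is bounded below on it. Hence for large $j$ the filling $f^j\circ\mu$ of $f^j\circ\eta$ lies in $\R_K(Y)$. On the other hand, $f$ maps $\R_K(Y)^{(n)}$ into itself. By $j$ applications of Lemma~\ref{lem:line}, the spheres $\eta$ and $f^j\circ\eta$ are homotopic in $\R_{BKB}(Y)$.
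\end{proof}

Borrowing the idea of the ``guaranteed shift'' from Bieri and Geoghegan \cite{BG03}, we define the \textbf{shift} of a map $f$ with respect to a character $\chi$ as
\[\sh_\chi(f):=\inf_x\big(\chi(f(x))-\chi(x)\big).\]
It satisfies $\sh_\chi(f\circ f')\ge\sh_\chi(f)+\sh_\chi(f')$. If $f$ is $B$-bounded, then $\sh_\chi(f)\ge\min\chi(B)>-\infty$.

\begin{cor}[$\TopS^n$ from a positive shift]\label{cor:shift}
Let $G$ be of type $\mathrm C_n$, let $K$ be an absorbing scale, and put $X:=\R_K(G)^{(n)}$. If some bounded map $f\colon X\to X$ has $\sh_\chi(f)>0$, then $\chi\in\TopS^n(G)$.
\end{cor}

\begin{proof}
Given a scale $C$, choose a scale $K'\supseteq C\cup K$ with $\R_C(G)\prec\R_{K'}(G)$, and a bounded map $r\colon\R_{K'}(G)^{(n)}\to X$. For large $j$, the bounded self-map $f^j\circ r$ of $\R_{K'}(G)^{(n)}$ has positive shift. Lemma~\ref{lem:raise}, with $v=\chi$ and $s=0$, gives a scale $D$ with $\R_C(G_\chi)\prec\R_D(G_\chi)$.
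\end{proof}

\subsection{From a normal subgroup to the whole group}

The following proposition is needed only for the converse in Theorem~\ref{thm:D}. For the homological $\Sigma$-sets of discrete groups, see \cite[Theorem~1.5]{KM20}.

\begin{prop}[Ascent]\label{prop:ascent}
Let $G$ be of type $\mathrm C_n$ and let $\psi$ be a character of $G$ with $0\ne\psi|_N\in\TopS^n(N)$. Then $\psi\in\TopS^n(G)$.
\end{prop}

\begin{proof}
Let $K$ be an absorbing scale for $G$ and put $X:=\R_K(G)^{(n)}$. For $z\in N$, let
\[P_z:=\{w\in N\mid\psi(w)\ge\psi(z)\}=zP_1.\]
This set is invariant under conjugation by $G$, so $K^kP_z=P_zK^k$. Since $P_1$ is coarsely $(n-1)$-connected, Lemma~\ref{lem:nbhd}~(1) shows that the family $\{K^kP_z\mid z\in N,\ 0\le k\le n\}$ is uniformly so. Choose filling scales $C_0,\dots,C_n$ for this family, and a bounded map $r\colon\R_{C_n}(G)^{(n)}\to X$. Then, using $\psi|_N\neq0$, choose $z\in N$ with
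\[\psi(z)+n\min\psi(K)+\sh_\psi(r)>0.\]

We construct, for $k=0,\dots,n$, a scale $B_k$ and a $B_k$-bounded map $f\colon X^{(k)}\to\R_{C_k}(G)^{(n)}$ such that
\[\supp f(x)\subseteq\supp(x)K^kP_z\quad\text{for all }x\in X^{(k)}.\]
On vertices, put $f(g):=gz$. For the step from $k$ to $k+1$, let $A:=KB_k\cap K^{k+1}P_z$, and choose a finite $F\subseteq K^{k+1}P_z$ with $\R_{C_k}(A)\prec\R_{C_{k+1}}(A\cup F)$. For a $(k+1)$-simplex $\sigma$ with a vertex $g$, we have $\sigma\subseteq gK$ and thus $f(\partial\sigma)\subseteq\R_{C_k}(gA)$. Extend $f$ to a map of $\sigma$ into $\R_{C_{k+1}}(g(A\cup F))$, and let $B_{k+1}$ be a scale containing $KB_k\cup F$.

The resulting map has $\sh_\psi(f)\ge\psi(z)+n\min\psi(K)$. So $r\circ f$ is a bounded self-map of $X$ with positive shift, and Corollary~\ref{cor:shift} applies.
\end{proof}

\section{Extending characters over amenable quotients}\label{sec:extension}

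We extend a character outside $\TopS^n(N)$ in two steps. The first makes no assumption on $Q$.

\begin{prop}[A superadditive extension]\label{prop:ell}
Suppose $N$ is of type $\mathrm C_n$, and let $\chi\notin\TopS^n(N)$ be a $G$-invariant character of $N$. Then there is a function $\ell\colon G\to\RR$, bounded on compact sets, such that $\ell|_N=\chi$ and
\[\ell(gh)\ge\ell(g)+\ell(h)\quad\text{for all }g,h\in G.\]
\end{prop}

\begin{proof}
Let $K$ be an absorbing scale for $N$ and put $X:=\R_K(N)^{(n)}$. For $g\in G$, let $\alpha_g$ be the automorphism $w\mapsto gwg^{-1}$ of $N$. Let $\mathcal M_g$ be the set of continuous maps $f\colon X\to X$ for which there is a compact $B\subseteq N$ with
\[\supp f(x)\subseteq\alpha_g(\supp x)\,B\quad\text{for all }x\in X.\]
Define
\[\ell(g):=\sup\{\sh_\chi(f)\mid f\in\mathcal M_g\}.\]

We first show that $\ell$ is bounded below on each compact $L\subseteq G$. The set $\bigcup_{g\in L}\alpha_g(K)$ is a continuous image of $L\times K$, so it lies in a scale $C$ of $N$. Choose a bounded map $r\colon\R_C(N)^{(n)}\to X$. For $g\in L$, the automorphism $\alpha_g$ induces a simplicial map $X\to\R_C(N)^{(n)}$, which has shift $0$ because $\chi$ is $G$-invariant. Then $r\circ\alpha_g\in\mathcal M_g$, and so $\ell(g)\ge\sh_\chi(r)>-\infty$.

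Next, let $f\in\mathcal M_g$ and $f'\in\mathcal M_h$, with associated compact sets $B$ and $B'$. Then
\[\supp f(f'(x))\subseteq\alpha_{gh}(\supp x)\,\alpha_g(B')B,\]
so $f\circ f'\in\mathcal M_{gh}$. Hence $\ell(gh)\ge\ell(g)+\ell(h)$ holds in $\RR\cup\{+\infty\}$.

Now we use the hypothesis on $\chi$. The set $\mathcal M_1$ consists of the bounded self-maps of $X$, and by Corollary~\ref{cor:shift} none of them has positive shift. Therefore
\[\ell(g)+\ell(g^{-1})\le\ell(1)\le0.\]
Together with the lower bound, this shows that $\ell$ is finite and bounded on compact sets.

Finally, let $z\in N$. Left translation by $z$ has shift $\chi(z)$, and it lies in $\mathcal M_z$ since $zw=\alpha_z(w)z$. Thus $\ell(z)\ge\chi(z)$. Applying this to $z^{-1}$ gives $\ell(z)\le-\ell(z^{-1})\le\chi(z)$.
\end{proof}

The second step is the averaging argument familiar from the vanishing of bounded cohomology of amenable groups \cite{Joh72}.

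\begin{thm}[Extending characters]\label{thm:extension}
Suppose $N$ is of type $\mathrm C_n$ and $Q$ is amenable. Then every $G$-invariant character $\chi$ of $N$ with $\chi\notin\TopS^n(N)$ extends to a character of $G$.
\end{thm}

\begin{proof}
Let $\ell$ be as in Proposition~\ref{prop:ell}. For $x\in G$ and $z\in N$ we have $\ell(xz)\ge\ell(x)+\chi(z)$ and $\ell(x)\ge\ell(xz)-\chi(z)$, so equality holds. Since $\ell$ might not be measurable, we pass to the real-valued upper semicontinuous function
\[u(x):=\inf\{\sup\ell(U)\mid U\text{ a neighborhood of }x\}.\]
Translations are homeomorphisms, so for $g,x\in G$ and $z\in N$,
\[u(xz)=u(x)+\chi(z),\qquad u(gx)\ge\ell(g)+u(x).\]
By the first relation, $b_g(xN):=u(gx)-u(x)$ is a well-defined function on $Q$. The second, applied to $(g,x)$ and to $(g^{-1},gx)$, gives
\begin{equation}\label{eq:bounds}
\ell(g)\le b_g\le-\ell(g^{-1}).
\end{equation}
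Directly from the definition,
\begin{equation}\label{eq:cocycle}
b_{gh}(y)=b_g(p(h)y)+b_h(y)\quad\text{for all }y\in Q.
\end{equation}

We check that $b_g$ is Borel. Fix a left Haar measure on $N$ and a Bruhat function $\beta\colon G\to\RR_{\ge0}$ \cite[Chapter~VII, \S2]{Bou04}. That is, $\beta$ is continuous, its support meets $LN$ in a compact set for each compact $L$, and $\int_N\beta(xz)\,dz=1$ for all $x$. The function
\[\Phi(x):=-\int_N\beta(xz)\chi(z)\,dz\]
is continuous and satisfies $\Phi(xz)=\Phi(x)+\chi(z)$. So $u-\Phi$ descends to an upper semicontinuous function $\bar u$ on $Q$. As $b_g$ differs from $y\mapsto\bar u(p(g)y)-\bar u(y)$ by a continuous function, it is Borel.

Let $\mathfrak m$ be a left-invariant mean on $L^\infty(Q)$ and put $\psi(g):=\mathfrak m(b_g)$. By \eqref{eq:cocycle}, $\psi$ is a homomorphism. By \eqref{eq:bounds}, we have $\ell(g)\le\psi(g)\le-\ell(g^{-1})$. Hence $\psi|_N=\chi$. Moreover, $\psi$ is bounded on a neighborhood of $1$, and a homomorphism to $\RR$ with this property is continuous.
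\end{proof}

\begin{cor}[Central extensions]\label{cor:central}
Let $M\supseteq N$ be a closed normal subgroup of $G$ such that $G/M$ is amenable, $M/N$ is central in $Q$, and $M^\perp=N^\perp$. If $M$ is of type $\mathrm C_n$, then so is $N$.
\end{cor}

\begin{proof}
Let $\chi$ be a nonzero character of $M$ that vanishes on $N$. It is $G$-invariant since $[G,M]\subseteq N$, and it does not extend to $G$ since $M^\perp=N^\perp$. By Theorem~\ref{thm:extension}, it lies in $\TopS^n(M)$. So does the zero character, and Theorem~\ref{thm:BHQ}~(6) applies to $N\le M$.
\end{proof}

For nilpotent $Q$, this already proves the first assertion of Theorem~\ref{thm:A}. Indeed, Theorem~\ref{thm:BHQ}~(6) shows that $p^{-1}(\overline{\gamma_2Q})$ is of type $\mathrm C_n$, and the corollary passes from $p^{-1}(\overline{\gamma_kQ})$ to $p^{-1}(\overline{\gamma_{k+1}Q})$ for each $k\ge2$.

\begin{rem}[Amenability is needed]\label{rem:thompson}
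Consider the piecewise linear homeomorphisms of $\RR$ that preserve $\ZZ[\frac12]$, have slopes in $2^\ZZ$, and whose breakpoints are dyadic and do not accumulate. Let $\tau(x)=x+1$. Those homeomorphisms that agree with a power of $\tau$ near each end form Thompson's group $F$. Those that commute with $\tau$ form a central extension $\widetilde T$ of Thompson's group $T$ by $\langle\tau\rangle$. Both groups are finitely generated \cite{Bri96,CFP96}.

The group $\widetilde T$ normalizes $F$, so we may take $N=F$ inside the discrete group $G=F\widetilde T$, with $Q\cong T$. The character $\chi\colon F\to\ZZ$ that records the translation near $+\infty$ is $G$-invariant. Its kernel is a strictly ascending union of subgroups, hence not finitely generated, so one of $\pm\chi$ lies outside $\Sigma^1(F)$. Neither extends to $G$. Indeed, $\chi(\tau)=1$, whereas every character of the finitely generated group $\widetilde T$ kills $\tau$, which has $2^k$-th roots for all $k$.
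\end{rem}

\section{Characters of co-abelian subgroups}\label{sec:abelian}

We now extend Theorem~\ref{thm:BHQ}~(6) to nonzero characters. The strategy is that of \cite[Section~11]{BHQa}, where fillings are pushed towards the preimage of a point in euclidean space. Here the point is replaced by a ray. For discrete groups the result is due to Kochloukova and Mendon\c{c}a \cite{KM20}.

\begin{prop}[Descent along abelian quotients]\label{prop:descent}
Suppose $Q$ is abelian, and let $\psi$ be a character of $G$ with $\RR_{\ge0}\psi+N^\perp\subseteq\TopS^n(G)$. Then $\psi|_N\in\TopS^n(N)$.
\end{prop}

\begin{proof}
Put $\chi:=\psi|_N$. By Theorem~\ref{thm:BHQ}~(6), we may assume $\chi\ne0$. Since $0\in\TopS^n(G)$, the group $G$ is of type $\mathrm C_n$, and $Q$ is compactly generated. Hence $Q$ is the product of $\ZZ^{m_1}\times\RR^{m_2}$ with a compact group \cite[Theorem~24]{Mor77}. Put $m:=m_1+m_2$, let $\pi\colon G\to\RR^m$ be the resulting homomorphism, and define
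\[\rho:=(\pi,\psi)\colon G\to\RR^{m+1},\qquad\Lambda:=\{0\}\times\RR_{\ge0},\qquad v(g):=-\dist(\rho(g),\Lambda).\]
Note that $|v(gh)-v(g)|\le\Vert\rho(h)\Vert$. For compact $A\subseteq G$, write $\Vert A\Vert:=\max_{h\in A}\Vert\rho(h)\Vert$. For $s\le0$, put $Y_s:=\{g\in G\mid v(g)\ge s\}$.

\begin{claim}\label{claim:nbhd}
For each $s\le0$ there is a scale $B$ with $N_\chi\subseteq Y_s\subseteq N_\chi B$.
\end{claim}

\begin{proof}
The first inclusion holds because $\rho(N_\chi)\subseteq\Lambda$. Elements $g\in Y_s$ satisfy $\Vert\pi(g)\Vert\le|s|$ and $\psi(g)\ge s$. So $p(Y_s)$ has compact closure, and $Y_s\subseteq NL$ for some compact $L\subseteq G$. Choose $z\in N$ with $\chi(z)\le s-\max\psi(L)$. If $g=wl\in Y_s$ with $w\in N$ and $l\in L$, then $\chi(w)\ge\chi(z)$, so $g=(wz^{-1})(zl)\in N_\chi zL$. Take $B\supseteq zL$.
\end{proof}

Consider the compact set of characters
\[\Theta:=\{h\mapsto\langle\rho(h),e\rangle\mid e\in\RR^{m+1},\ \Vert e\Vert=1,\ e_{m+1}\ge0\}\subseteq\RR_{\ge0}\psi+N^\perp.\]
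As $\pi(G)$ spans $\RR^m$ and $\rho(N)$ spans the last axis, $\rho(G)$ spans $\RR^{m+1}$. Therefore $\Theta\subseteq\TopS^n(G)\setminus\{0\}$. Far from $\Lambda$, the function $v$ is well approximated by these characters.

\begin{claim}\label{claim:linear}
For each $g\in G$ with $v(g)<0$ there is $\theta_g\in\Theta$ such that, for all $h\in G$,
\[\theta_g(h)-\frac{\Vert\rho(h)\Vert^2}{2|v(g)|}\le v(gh)-v(g)\le\theta_g(h).\]
\end{claim}

\begin{proof}
The point of $\Lambda$ closest to $\rho(g)$ is $y=(0,\max\{\psi(g),0\})$. Write $y-\rho(g)=de$, with $d=|v(g)|$ and $\Vert e\Vert=1$. Then $e_{m+1}\ge0$, so $e$ defines a character $\theta_g\in\Theta$. Put $a:=\rho(h)$. By convexity of $\Lambda$, every $y'\in\Lambda$ satisfies $\langle y'-y,e\rangle\ge0$, and so
\[\Vert y'-\rho(gh)\Vert\ge\langle y'-\rho(g)-a,e\rangle\ge d-\langle a,e\rangle.\]
This gives the upper bound. The lower bound follows from
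\[\Vert y-\rho(gh)\Vert=\Vert de-a\Vert\le\frac{d^2+\Vert de-a\Vert^2}{2d}=d-\langle a,e\rangle+\frac{\Vert a\Vert^2}{2d}.\qedhere\]
\end{proof}

By Lemma~\ref{lem:rips}, we may fix filling scales $C_0,\dots,C_n$ for the family $\{G\}\cup\{tG_\theta\mid t\in G,\ \theta\in\Theta\}$.

\begin{claim}\label{claim:fill}
For each $k<n$, each $c\in\RR$ and each compact $A\subseteq G$, there is a compact $A'\supseteq A$ such that $\R_{C_k}(A)\prec\R_{C_{k+1}}(A')$ and
\[\R_{C_k}\big(A\cap\{\theta\ge c\}\big)\prec\R_{C_{k+1}}\big(A'\cap\{\theta\ge c-1\}\big)\quad\text{for all }\theta\in\Theta.\]
\end{claim}

\begin{proof}
Fix $\theta_0\in\Theta$ and let $A_0:=A\cap\{\theta_0\ge c-\frac12\}$. If $A_0\ne\emptyset$, choose $t\in A_0$ minimizing $\theta_0$, so that $A_0\subseteq tG_{\theta_0}\subseteq\{\theta_0\ge c-\frac12\}$. There is then a finite $F\subseteq tG_{\theta_0}$ with $\R_{C_k}(A_0)\prec\R_{C_{k+1}}(A_0\cup F)$. If $A_0=\emptyset$, put $F:=\emptyset$.

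The characters $\theta$ with $|\theta-\theta_0|<\frac12$ on $A\cup F$ form a neighborhood of $\theta_0$, and they satisfy
\[A\cap\{\theta\ge c\}\subseteq A_0,\qquad A_0\cup F\subseteq\{\theta\ge c-1\}.\]
Cover $\Theta$ by finitely many such neighborhoods, and let $A'$ be the union of $A$ with the corresponding sets $F$. This gives the displayed relation. Adding one more finite set to $A'$ ensures $\R_{C_k}(A)\prec\R_{C_{k+1}}(A')$.
\end{proof}

Now let $C$ be any scale. Choose a scale $K\supseteq C\cup C_n$ with $\R_C(G)\prec\R_K(G)$, and put $X:=\R_K(G)^{(n)}$ and $c_k:=2(n-k)+1$.

\begin{claim}\label{claim:map}
For $k=0,\dots,n$ there are a scale $B_k$, a number $s_k<0$ and a $B_k$-bounded map $f\colon X^{(k)}\to\R_{C_k}(G)^{(n)}$ such that
\[v(x)\le s_k\quad\implies\quad v(f(x))\ge v(x)+c_k.\]
\end{claim}

\begin{proof}
Since $\Theta$ is compact and does not contain $0$, there is a finite $T\subseteq G$ such that each $\theta\in\Theta$ exceeds $c_0+1$ somewhere on $T$. If $v(g)<0$, put $f(g):=gt$ for some $t\in T$ with $\theta_g(t)>c_0+1$. Otherwise put $f(g):=g$. By Claim~\ref{claim:linear}, the case $k=0$ holds for any $B_0\supseteq T$ and any $s_0<0$ with $2|s_0|\ge\Vert T\Vert^2$.

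For the step from $k$ to $k+1$, apply Claim~\ref{claim:fill} to $A:=KB_k$ and $c:=c_k$. Let $\sigma$ be a $(k+1)$-simplex of $X$, and let $g$ be a vertex of $\sigma$ minimizing $v$. Then $f(\partial\sigma)\subseteq\R_{C_k}(gA)$. If $v(g)>s_k-\Vert K\Vert$, extend $f$ in any way to a map of $\sigma$ into $\R_{C_{k+1}}(gA')$.

Suppose instead that $v(g)\le s_k-\Vert K\Vert$. Then all $x\in\partial\sigma$ satisfy $v(g)\le v(x)\le s_k$. By the inductive hypothesis and Claim~\ref{claim:linear}, each $gh\in\supp f(x)$ satisfies
\[\theta_g(h)\ge v(gh)-v(g)\ge c_k.\]
So we may extend $f$ to a map of $\sigma$ into $\R_{C_{k+1}}\big(g(A'\cap\{\theta_g\ge c_k-1\})\big)$.

Let $B_{k+1}$ be a scale containing $A'$, and choose $s_{k+1}\le s_k-\Vert K\Vert$ with $2|s_{k+1}|\ge\Vert A'\Vert^2$. For $x\in X^{(k)}$, the required implication follows from the inductive hypothesis. If $x$ is interior to $\sigma$ and $v(x)=v(g)\le s_{k+1}$, then $f(x)$ was defined in the second way, and Claim~\ref{claim:linear} gives
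\[v(f(x))\ge v(g)+(c_k-1)-1=v(x)+c_{k+1}.\qedhere\]
\end{proof}

For $k=n$ we obtain a $B_n$-bounded map $f\colon X\to X$. Put $s:=s_n-\Vert B_n\Vert$. If $v(x)\le s_n$, then $v(f(x))\ge v(x)+1$. If $v(x)>s_n$, then $v(f(x))\ge s$ by boundedness. Lemma~\ref{lem:raise} therefore provides a scale $D$ with $\R_C(Y_s)\prec\R_D(Y_s)$. By Claim~\ref{claim:nbhd} and Lemma~\ref{lem:nbhd}~(2), it follows that $\R_C(N_\chi)\prec\R_{BDB}(N_\chi)$ for some scale $B$. As $C$ was arbitrary, $\chi\in\TopS^n(N)$.
\end{proof}

\section{Co-nilpotent subgroups}\label{sec:nilpotent}

\subsection{The main theorem}

For the converse statements we need the $\Sigma$-sets of the quotient.

\begin{lem}[Nilpotent groups]\label{lem:nilpotent}
If $Q$ is compactly generated and compact-by-nilpotent, then all its characters lie in $\TopS^n(Q)$.
\end{lem}

\begin{proof}
Characters vanish on compact subgroups, so by Theorem~\ref{thm:BHQ}~(3) and (4) we may assume $Q$ is nilpotent, say of class $c$. For $c\le1$, use Theorem~\ref{thm:BHQ}~(3).

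For $c\ge2$, let $Z:=\overline{\gamma_cQ}$. The central subgroup $\gamma_cQ$ is generated by the $c$-fold commutators of elements of a compact generating set, and these form a compact set. Together with a compact identity neighborhood of $Z$, they generate an open dense subgroup of $Z$, hence all of $Z$. So $Z$ is compactly generated and abelian, and thus of type $\mathrm C_n$. Every character of $Q$ factors through $Q/Z$, so we conclude by induction on $c$ and Theorem~\ref{thm:BHQ}~(4).
\end{proof}

The following is Theorem~\ref{thm:D}, and its case $\chi=0$ is Theorem~\ref{thm:A}.

\begin{thm}[Invariant characters]\label{thm:main}
Suppose $Q$ is compact-by-nilpotent, and let $\chi$ be a $G$-invariant character of $N$.
\begin{enumerate}
\item If $\mathcal E(\chi)\subseteq\TopS^n(G)$, then $\chi\in\TopS^n(N)$.
\item If $Q$ is compactly generated and $\chi\in\TopS^n(N)$, then $\mathcal E(\chi)\subseteq\TopS^n(G)$.
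\end{enumerate}
\end{thm}

\begin{proof}
(1) The terms of an upper central series are closed, so there is a chain $N=N_0\le N_1\le\dots\le N_c=G$ of closed normal subgroups in which each $N_{i+1}/N_i$ is compact or central in $G/N_i$. The existence of such a chain implies that $Q$ is amenable. We show by induction on $c$ that if $\chi\notin\TopS^n(N)$, then some element of $\mathcal E(\chi)$ lies outside $\TopS^n(G)$. For $c=0$ this is trivial, so let $c\ge1$ and $M:=N_1$.

First, there is $\psi_0\in\mathcal E(\chi)$ with $\psi_0|_N\notin\TopS^n(N)$. If $N$ is not of type $\mathrm C_n$, take $\psi_0=0$. If it is, take the extension of $\chi$ given by Theorem~\ref{thm:extension}.

Next, there is a $G$-invariant character $\chi'\notin\TopS^n(M)$ of $M$ with $\chi'|_N\in\RR_{\ge0}\chi$. If $M/N$ is compact, take $\chi':=\psi_0|_M$ and use Theorem~\ref{thm:BHQ}~(2). If $M/N$ is central in $Q$, apply Proposition~\ref{prop:descent} to $N\le M$ and $\psi_0|_M$. It yields
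\[\chi'=\lambda\psi_0|_M+\xi\notin\TopS^n(M),\]
where $\lambda\ge0$ and $\xi$ is a character of $M$ vanishing on $N$. The first summand is $G$-invariant because it extends to $G$, and the second because $[G,M]\subseteq N$.

By induction, some character $\psi\notin\TopS^n(G)$ satisfies $\psi|_M\in\RR_{\ge0}\chi'$. Then $\psi\in\mathcal E(\chi)$, as required.

(2) By Theorem~\ref{thm:BHQ}~(1), $N$ is of type $\mathrm C_n$. Lemma~\ref{lem:nilpotent} and Theorem~\ref{thm:BHQ}~(4) then give $N^\perp\subseteq\TopS^n(G)$. In particular, $G$ is of type $\mathrm C_n$. If $\psi\in\mathcal E(\chi)\setminus N^\perp$, then $\psi|_N$ is nonzero and a positive multiple of $\chi$, so it lies in $\TopS^n(N)$. Proposition~\ref{prop:ascent} shows that $\psi\in\TopS^n(G)$.
\end{proof}

\subsection{Lower central series}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Apply Theorem~\ref{thm:A} to $N=\overline{\gamma_kG}$, whose quotient is nilpotent and compactly generated. Its first assertion gives $1\Rightarrow3$. For $k\ge2$ every character lies in $N^\perp$, so its converse gives $2\Rightarrow1$. The implication $3\Rightarrow2$ is trivial.
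\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
In the stated ranges, every subgroup of $G$ containing $[G,G]$ is finitely generated \cite[Theorems A and~D]{CEP22}. By Corollary~\ref{cor:B} with $n=1$, every $\gamma_kG$ is finitely generated. If $\gamma_kG\le H\le G$, then $H/\gamma_kG$ is a subgroup of a finitely generated nilpotent group. So it is finitely generated, and hence so is $H$. The $k$-th term of the Johnson filtration contains $\gamma_kG$ \cite[Section~1.1]{CEP22}.
\end{proof}

\begin{rem}[A second proof for discrete groups]\label{rem:discrete}
For $G$ discrete and $Q$ nilpotent, the first assertion of Theorem~\ref{thm:A} can be derived from two classical facts: the co-abelian criterion, and openness of $\Sigma^n$ in the sphere of rays of nonzero characters \cite[S\"atze A and~C]{Ren88}.

Suppose $N^\perp\subseteq\Sigma^n(G)$, but $N$ is not of type $\mathrm F_n$. The finitely generated nilpotent group $Q$ satisfies the ascending chain condition. After enlarging $N$, we may thus assume that $p^{-1}(L)$ is of type $\mathrm F_n$ for every nontrivial normal subgroup $L\le Q$. By the co-abelian criterion, $Q$ is not abelian. Let $A$ be a maximal abelian normal subgroup of $Q$. It is its own centralizer, so $[Q,A]\ne1$. Hence $M:=p^{-1}(A)$ and $M_1:=p^{-1}([Q,A])$ are of type $\mathrm F_n$.

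Let $S$ be the set of rays in $\Hom(A,\RR)$ whose pull-backs lie outside $\Sigma^n(M)$. It is closed and $Q$-invariant, and it is nonempty because $N$ is not of type $\mathrm F_n$. Every $q\in Q$ acts unipotently on $\Hom(A,\RR)$. So for $\chi\ne0$, the rays through $q^j\chi$ converge as $j\to\infty$ to the ray through the last nonzero vector of the form $(q-1)^d\chi$, and $q$ fixes this vector. Now take a central series $(Q_i)$ of $Q$ with cyclic factors. If the closed $Q$-invariant set $S^{Q_i}$ of fixed points is nonempty, applying this observation to a generator of $Q_{i+1}$ modulo $Q_i$ shows that $S^{Q_{i+1}}$ is nonempty. So $S$ contains a ray of $Q$-invariant characters. Their pull-backs vanish on $M_1$, and hence lie in $\Sigma^n(M)$ by the co-abelian criterion. This is a contradiction.

With the theorems of Bieri and Renz \cite{BR88} in place of those of Renz, the same argument applies to $\Sigma^n(G;\ZZ)$ and type $\mathrm{FP}_n$.
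\end{rem}

\section{Sharpness}\label{sec:sharp}

All groups in this section are discrete. Theorem~\ref{thm:A} fails already for virtually abelian quotients. If $Q$ is the infinite dihedral group and $G=\ZZ\wr Q$, then $N^\perp=\{0\}\subseteq\Sigma^1(G)$, but $N$ is not finitely generated. The following proof generalizes this example.

\begin{thm}[Sharpness]\label{thm:sharp}
Let $Q$ be finitely generated and virtually solvable. The equivalence
\[N\text{ is finitely generated}\iff N^\perp\subseteq\Sigma^1(G)\]
holds for all sequences $1\to N\to G\to Q\to1$ with $G$ finitely generated if and only if $Q$ is finite-by-nilpotent.
\end{thm}

\begin{proof}
($\Leftarrow$) This is a special case of Theorem~\ref{thm:A}.

($\Rightarrow$) Suppose $Q$ is not finite-by-nilpotent, and write $Q':=[Q,Q]$. By the co-abelian criterion, $N^\perp\subseteq\Sigma^1(G)$ holds if and only if $p^{-1}(Q')$ is finitely generated. If $Q'$ is not finitely generated, the equivalence thus fails for $G=Q$. So assume it is. It now suffices to find a $\ZZ Q$-module $W$ that is finitely generated over $\ZZ Q'$ but not over $\ZZ$, since then the equivalence fails for $G=W\rtimes Q$.

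Such a module may be pulled back from any quotient of $Q$. Finitely generated finite-by-nilpotent groups are finitely presented, so by Zorn's Lemma we may assume that all proper quotients of $Q$ are finite-by-nilpotent. Then $Q$ has no nontrivial finite normal subgroup. Its center is also trivial. This follows from the theorems of Baer and Hall that a group is finite-by-nilpotent if and only if some finite term of its upper central series has finite index \cite{Hal56}.

Being infinite and virtually solvable, $Q$ has a nontrivial abelian normal subgroup $A$. Replacing it by $[Q,A]\ne1$, we may assume $A\le Q'$. The group $Q'/A$ is virtually polycyclic, hence finitely presented, so $A$ is finitely generated over $\ZZ Q'$. If it is not finitely generated over $\ZZ$, take $W:=A$.

Otherwise, the torsion subgroup of $A$ is finite and normal in $Q$, so $A$ is free abelian. Pass to a nontrivial $Q$-invariant subgroup of least rank, and call it $A$ again. Then $V:=A\otimes\QQ$ is an irreducible module over $\bar Q:=Q/A$, and $V^{\bar Q}=0$ because $Q$ has trivial center. Let $E\le\bar Q$ be a finite normal subgroup with nilpotent quotient. A finite-dimensional module over a nilpotent group has vanishing cohomology if it has no nonzero invariants \cite{Rob76}. Therefore
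\[H^2(\bar Q;V)\cong H^2(\bar Q/E;V^E)=0.\]
So the inclusion $A\to V$ extends to a homomorphism $Q\to V\rtimes\bar Q$ over $\bar Q$. In other words, $Q$ acts affinely on $V$, with linear parts preserving $A$, and with $A$ acting by its own translations. As $Q$ is finitely generated, the orbit $\Omega$ of $0$ lies in $\frac1dA$ for some integer $d\ge1$. Hence $\Omega$ is infinite and consists of finitely many $A$-orbits. The permutation module $W:=\ZZ\Omega$ is as required.
\end{proof}

If $Q$ is virtually polycyclic, then $Q'$ is finitely generated. So for every such $Q$ that is not finite-by-nilpotent, the proof gives a sequence with $N^\perp\subseteq\Sigma^1(G)$ and $N$ not finitely generated.

\begin{thebibliography}{BHQb}

\bibitem[AT97]{AT97} H.~Abels and A.~Tiemeyer, \emph{Compactness properties of locally compact groups}, Transform. Groups 2 (1997), 119--135.

\bibitem[BG03]{BG03} R.~Bieri and R.~Geoghegan, \emph{Connectivity properties of group actions on non-positively curved spaces}, Mem. Amer. Math. Soc. 161 (2003), no.~765.

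\bibitem[BNS87]{BNS87} R.~Bieri, W.~D.~Neumann and R.~Strebel, \emph{A geometric invariant of discrete groups}, Invent. Math. 90 (1987), 451--477.

\bibitem[BR88]{BR88} R.~Bieri and B.~Renz, \emph{Valuations on free resolutions and higher geometric invariants of groups}, Comment. Math. Helv. 63 (1988), 464--497.

\bibitem[Bou04]{Bou04} N.~Bourbaki, \emph{Integration II, Chapters 7--9}, Springer, 2004.

\bibitem[Bri96]{Bri96} M.~G.~Brin, \emph{The chameleon groups of Richard J.~Thompson: automorphisms and dynamics}, Publ. Math. Inst. Hautes \'Etudes Sci. 84 (1996), 5--33.

\bibitem[BHQa]{BHQa} K.-U.~Bux, E.~Hartmann and J.~P.~Quintanilha, \emph{Geometric invariants of locally compact groups: the homotopical perspective}, arXiv:2410.19501.

\bibitem[BHQb]{BHQb} K.-U.~Bux, E.~Hartmann and J.~P.~Quintanilha, \emph{Geometric invariants of locally compact groups: the homological perspective}, arXiv:2411.13272.

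\bibitem[CFP96]{CFP96} J.~W.~Cannon, W.~J.~Floyd and W.~R.~Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. 42 (1996), 215--256.

\bibitem[CEP22]{CEP22} T.~Church, M.~Ershov and A.~Putman, \emph{On finite generation of the Johnson filtrations}, J. Eur. Math. Soc. 24 (2022), 2875--2914.

\bibitem[EH18]{EH18} M.~Ershov and S.~He, \emph{On finiteness properties of the Johnson filtrations}, Duke Math. J. 167 (2018), 1713--1759.

\bibitem[FK24]{FK24} S.~P.~Fisher and K.~Klinge, \emph{Dimension drop in residual chains}, arXiv:2410.08153.

\bibitem[Hal56]{Hal56} P.~Hall, \emph{Finite-by-nilpotent groups}, Proc. Cambridge Philos. Soc. 52 (1956), 611--616.

\bibitem[Joh72]{Joh72} B.~E.~Johnson, \emph{Cohomology in Banach algebras}, Mem. Amer. Math. Soc. 127 (1972).

\bibitem[Kli23]{Kli23} K.~Klinge, \emph{Sigma invariants for partial orders on nilpotent groups}, arXiv:2311.00620.

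\bibitem[KM20]{KM20} D.~H.~Kochloukova and L.~Mendon\c{c}a, \emph{On the Bieri--Neumann--Strebel--Renz $\Sigma$-invariants of the Bestvina--Brady groups}, arXiv:2010.03689.

\bibitem[Kuc26]{Kuc26} B.~Kuckuck, \emph{Finiteness properties of fibre products over virtually nilpotent quotients}, arXiv:2609.08911.

\bibitem[Mor77]{Mor77} S.~A.~Morris, \emph{Pontryagin duality and the structure of locally compact abelian groups}, London Math. Soc. Lecture Note Ser. 29, Cambridge University Press, 1977.

\bibitem[Ren88]{Ren88} B.~Renz, \emph{Geometrische Invarianten und Endlichkeitseigenschaften von Gruppen}, doctoral dissertation, Universit\"at Frankfurt, 1988.

\bibitem[Rob76]{Rob76} D.~J.~S.~Robinson, \emph{The vanishing of certain homology and cohomology groups}, J. Pure Appl. Algebra 7 (1976), 145--167.

\end{thebibliography}

\end{document}
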